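# The nonlinear Landau equation and the non-cutoff Boltzmann equation from Newton's laws at low density

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the nonlinear, spatially inhomogeneous Landau equation, with its Coulomb logarithm, from Newtonian particles interacting through a weak screened Coulomb potential. The data may be large and far from equilibrium. Convergence holds on the whole lifespan of the smooth Landau solution, at a rate that is optimal in the coupling. We also derive the homogeneous Landau equation for all times, and the nonlinear non-cutoff Boltzmann equation for every potential $|x|^{-s}$, $s>1$. The coupling tends to zero sufficiently slowly, in a regime that depends only on the potential. The new ingredient is a stability theory for the Boltzmann equation that is uniform in the collision rate and needs no coercivity. We combine it with the long-time Boltzmann–Grad theorem of Deng, Jiang and Wu.

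## 1. Introduction

### 1.1 The model

Let $\Phi(x)=\phi(|x|)$ on $\mathbb R^3$, with $\phi(\rho)=\chi(\rho)\rho^{-s}$ and $s\ge0$. We always assume:

**(P1)** $\chi$ is continuous and nonincreasing, $\chi(0)=1$, and $\chi=0$ on $[1,\infty)$. On $(0,1)$ it is $C^2$, and $|\chi'|+\rho|\chi''|$ is bounded.

For the results on particles we also assume:

**(P2)** $s\ge1$, and on $(0,1)$ we have $(\rho\phi)''\ge0$ and $-\phi'\ge c(1-\rho)^\nu$ for some $c,\nu>0$.

Examples are $\phi=(1-\rho)_+^3/\rho$ and $\phi=(\rho^{-s}-1)_+$ with $s\geq 1$.

For $0<\alpha\le\frac12$, consider the Hamiltonian
$$\tfrac12\sum_i|v_i|^2+\alpha\sum_{i<j}\Phi\Big(\frac{x_i-x_j}{\varepsilon}\Big).$$
Given a probability density $f_0$ on $\mathbb R^6$, the initial state is a Poisson process of intensity $Nf_0$, conditioned on $|x_i-x_j|\ge\varepsilon$ for $i\ne j$. The evolution is deterministic. With $z_i=(x_i,v_i)$, the correlation functions $f_j$, $j\ge1$, are defined by
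$$\mathbb E\sum_{i_1,\dots,i_j\ \rm distinct}\psi(z_{i_1}(t),\dots,z_{i_j}(t))=N^j\int\psi\, f_j(t).$$

We next define the collision operators. Given $f,v,v_*$, put $r=|v-v_*|$, $\sigma_0=(v-v_*)/r$ and
$$G(\sigma)=f\Big(\frac{v+v_*+r\sigma}2\Big)f\Big(\frac{v+v_*-r\sigma}2\Big),\qquad\sigma\in S^2 .$$
Let $A(\theta)$ be the mean of $G-G(\sigma_0)$ over the circle $\sigma\cdot\sigma_0=\cos\theta$. For a radial potential $U$, let $\theta_U(b,r)$ be the deflection angle of two unit masses with impact parameter $b$ and relative speed $r$. The Boltzmann and Landau operators are
$$B_U(f)(v)=2\pi\int_{\mathbb R^3}\int_0^\infty A(\theta_U(b,r))\,r\,b\,db\,dv_*,$$
$$Q_L(f)(v)=2\pi\,\nabla_v\cdot\int_{\mathbb R^3}\frac{P^\perp_{v-v_*}}{|v-v_*|}(\nabla_v-\nabla_{v_*})\big[f(v)f(v_*)\big]dv_*,$$
where $P_z^\perp$ is the orthogonal projection onto $z^\perp$. Set
$$k(\rho)=-\rho\phi'(\rho),\qquad I(b)=\int_0^1\frac{k(b/\tau)\,d\tau}{\sqrt{1-\tau^2}},$$
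and, for $s<1$, $c_\Phi=\int_0^1I(b)^2b\,db\in(0,\infty)$. The normalization $d_\alpha$, the limit operator $Q_0$ and the rate $\eta_\alpha$ are as follows.

| | $d_\alpha$ | $Q_0$ | $\eta_\alpha$ |
|---|---|---|---|
| $0\le s<1$ | $c_\Phi\alpha^2$ | $Q_L$ | $\alpha^\vartheta$, for any fixed $\vartheta\in(0,1)$ with $s(2+\vartheta)<2$ |
| $s=1$ | $\alpha^2\log(1/\alpha)$ | $Q_L$ | $1/\log(1/\alpha)$ |
| $s>1$ | $\alpha^{2/s}$ | $B_U$ with $U=\rho^{-s}$ (no cutoff) | $o(1)$, defined in Lemma 4.3 |

Put $Q_\alpha=d_\alpha^{-1}B_{\alpha\Phi}$. For $\delta,\delta_0\in[0,1]$ we consider
$$\partial_tF+\delta\,v\cdot\nabla_xF=Q_\alpha(F),\tag{1.1}$$
$$\partial_tf+\delta_0\,v\cdot\nabla_xf=Q_0(f).\tag{1.2}$$
The main case is $\delta=\delta_0=1$.

Let $\mathcal G_\beta=e^{-\beta|v|^2}\mathcal S(\mathbb R^6)$, where $\mathcal S$ is the Schwartz space. A *regular solution* on $[0,T]$ is a nonnegative solution in $C([0,T];\mathcal G_\beta)$ for some $\beta>0$. By Theorem 3(a), every nonnegative $f_0\in\mathcal G_\beta$ generates a unique regular solution of (1.2), with a maximal lifespan $T_*\in(0,\infty]$. For the Landau equation, $T_*$ is simply the lifespan in the Schwartz class (Lemma 6.1).

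### 1.2 Results

**Theorem 1 (from Newton to Landau and to non-cutoff Boltzmann).** *Assume (P1) and (P2). There is a function $\varepsilon_*(\alpha)>0$, depending only on $\Phi$, with the following property. Let $f_0\in\mathcal G_\beta$ be any probability density, and let $f$ be the regular solution of (1.2) with $\delta_0=1$. Let*
$$\alpha\to0,\qquad\varepsilon\le\varepsilon_*(\alpha),\qquad N\varepsilon^2d_\alpha=1 .$$
*Then for every $T<T_*$ there is $C$ such that, for all small $\alpha$ and all $j\le1/\alpha$,*
$$\sup_{t\le T}\|f_j(t)-f(t)^{\otimes j}\|_{L^1(\mathbb R^{6j})}\le Cj\,\eta_\alpha .$$
*For $s=1$ the rate $1/\log(1/\alpha)$ cannot be improved in general.*

The cases $j=1,2$ show that the empirical measure converges weakly, in probability, to $f(t)$.

With $a=\alpha^{1/s}\varepsilon$, the pair potential is $(a/|x|)^s\chi(|x|/\varepsilon)$. This is a power law screened at a distance $\varepsilon\gg a$. The scaling reads $Na^2=1$ for $s>1$, and $Na^2\log(\varepsilon/a)=1$ for $s=1$. In both cases the collision frequency $N\varepsilon^2$ diverges.

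**Theorem 2 (the homogeneous Landau equation, for all times).** *Assume (P1), (P2) and $s=1$. Let $g_0\in e^{-\beta|v|^2}\mathcal S(\mathbb R^3)$ and $n\in C_c^\infty(\mathbb R^3)$ be probability densities. Let $g$ be the global solution of $\partial_tg=Q_L(g)$ with datum $g_0$. Take $f_0=n(x)g_0(v)$, $\varepsilon\le\varepsilon_*(\alpha)$ and $N\varepsilon^2d_\alpha=1/\alpha$. Then for every $T<\infty$, all small $\alpha$ and all $j\le1/\alpha$,*
$$\sup_{t\le T}\big\|f_j(\alpha t)-[n(x)\,g(n(x)t,v)]^{\otimes j}\big\|_{L^1}\le\frac{C_Tj}{\log(1/\alpha)} .$$

Both results rest on the following theorem, which needs only (P1).

**Theorem 3 (the grazing limit for large data).**

*(a) Every nonnegative $f_0\in\mathcal G_\beta$ generates a regular solution of (1.2) on some interval $[0,T_0]$, $T_0>0$. Regular solutions are unique.*

*(b) Let $f\in C([0,T];\mathcal G_\beta)$ be any regular solution of (1.2). If $\eta_\alpha+|\delta-\delta_0|$ is small enough, then (1.1) has a regular solution $F^\alpha$ on all of $[0,T]$ with the same datum. It is bounded in $\mathcal G_{\beta/4}$ uniformly in $t,\alpha,\delta$, and*
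$$\sup_{t\le T}\|F^\alpha(t)-f(t)\|_{L^1}\le C(\eta_\alpha+|\delta-\delta_0|).$$

### 1.3 Previous results and what is new

*Derivations of the Landau and non-cutoff equations.* To my knowledge, all earlier derivations from Hamiltonian dynamics on a kinetic time interval are linear or linearized.

- Linear Landau equations were derived for a test particle in [KP, DGL, DR, Ca, BL]. Linear non-cutoff Boltzmann equations were derived in [DP, Ay].
- Le Bihan and Winter [LW] proved the trichotomy in the table for the linearized operators.
- Le Bihan [LB] used it to derive the linearized equations for equilibrium fluctuations, with $1/\alpha$ at most a power of $\log\log N$.
- For the nonlinear Landau equation there are consistency results and results for a truncated hierarchy [BPS, Wi].

*The cutoff Boltzmann equation.* Deng, Hani and Ma [DHM] derived it for hard spheres for as long as its solution exists. Deng, Jiang and Wu [DJW] did so for a fixed repulsive short-range potential. They also report an independent preprint by OpenAI on stable radial potentials.

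To use [DJW] here, one needs Boltzmann solutions that survive, with Gaussian bounds, for a diverging number $1/d_\alpha$ of mean free times. Theorem 3 supplies them.

*Nonlinear grazing limits.* Alexandre and Villani [AV] treat renormalized solutions, along subsequences and with a defect measure. Strong convergence to the Landau equation was known for homogeneous solutions [Go, HY] and near a Maxwellian [HZ, DHYZ]. For the removal of the angular cutoff with hard potentials, see [HJ].

Theorem 3 allows large inhomogeneous data with vacuum, and it uses the true, non-factorized scattering kernel. Theorems 1 and 2 appear to be the first derivations of these nonlinear equations from Newton's laws.

*Scope.* The function $\varepsilon_*$ is not explicit. The dense weak-coupling scaling $\alpha=\varepsilon^{1/2}$ is not covered, nor are unscreened potentials. Theorems 1 and 2 use the main theorem of the preprint [DJW], quoted in Section 6, and this is the only place where (P2) is needed. Theorem 2 also uses [GS]. The proof of Theorem 3 is self-contained.

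*Method.* We describe a collision by the two orthogonal sides $p,q$ of the rectangle formed by the four velocities. The symmetry $q\mapsto-q$ turns the small jumps into second differences. It also shows that the operator is symmetric up to a first-order term. This prevents a loss of derivatives without any lower bound on the solution.

The time-dependent Gaussian weight is borrowed from the local theories [AMUXY, HST]. Condition (H2) below is a Fourier form of the cancellation lemma of [ADVW].

## 2. Estimates independent of the collision rate

A *collision measure* is an $O(3)$-invariant positive measure $m$ on
$$\{(p,q)\in\mathbb R^3\times\mathbb R^3:\ p\cdot q=0,\ |q|\le|p|\}.$$
We write $z=p+q$ and $r=|z|$. The map $(p,q)\mapsto(p,-q)$ commutes with $O(3)$ and preserves each orbit. It therefore preserves $m$. Define
$$Q_m(F)(v)=\int\big[F(v+p)F(v+q)-F(v+z)F(v)\big]dm .$$
With $\langle z\rangle=(1+|z|^2)^{1/2}$, we impose the following conditions for all $\psi\ge0$ and $\xi\in\mathbb R^3$:
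$$\int\psi(z)\,dm\le C_m\int\psi(z)\langle z\rangle\,dz,\tag{C}$$
$$\int\min(1,|q|^2)\,\psi(z)\,dm\le\Lambda\int\psi(z)\big(|z|^{-1}+|z|\big)dz,\tag{H1}$$
$$\Big|\int_{r<1}\big(e^{i\xi\cdot p}-e^{i\xi\cdot z}\big)dm\Big|\le\Lambda .\tag{H2}$$
The cutoff condition (C) makes all integrals below absolutely convergent. We seek bounds that depend on $\Lambda$ but not on $C_m$.

In this section all norms are in $v$. We write $\|h\|$ for the $L^2$ norm and $\|h\|_\pm=\|\langle v\rangle^{\pm1}h\|$. Let $E(v)=\langle v\rangle^{-10}$. Bounded translations change $E$ by a bounded factor. Let $\omega$ satisfy $|D^j\omega|\lesssim E$ for $j\le2$, and set
$$\Gamma_\omega(g,h)(v)=\int\omega(v+z)\big[g(v+p)h(v+q)-g(v+z)h(v)\big]dm=\Gamma^+_\omega-\Gamma^-_\omega .$$

**Lemma 2.1.** *Under (C), $\|\Gamma^\pm_\omega(g,h)\|_-\lesssim C_m\|g\|\,\|h\|$.*

*Proof.* By (C) and Cauchy–Schwarz, $|\Gamma_\omega^-|\lesssim C_m\langle v\rangle|h(v)|\,\|g\|$. Also
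$$|\Gamma_\omega^+|^2\lesssim\int E(v+z)^2\langle z\rangle\,dm\ \int\langle z\rangle^{-1}g(v+p)^2h(v+q)^2\,dm .$$
The first factor is $\lesssim C_m\langle v\rangle^2$. Integrate the second in $v$, substitute $v\mapsto v-q$, and then $q\mapsto-q$. The result is
$$\int h(v)^2\int\langle z\rangle^{-1}g(v+z)^2\,dm\,dv\le C_m\|g\|^2\|h\|^2.\qquad\square$$

By (H1), the restriction of $m$ to $|q|>1$ satisfies (C) with constant $2\Lambda$. So Lemma 2.1 controls the large jumps uniformly. The restriction to $|q|\le1$ still satisfies (H1) and (H2), and is treated next.

**Lemma 2.2.** *Let $m$ satisfy (C), (H1), (H2) and be supported in $|q|\le1$. Let $L=\Gamma_\omega(g,\cdot)$, with formal adjoint $L^*$. With constants independent of $C_m$:*

*(a) $\|Lh\|_-\lesssim\|g\|_{H^4}\|h\|_{H^2}$;*

*(b) $\|Lh\|_-\lesssim\|g\|\,\|h\|_{H^4}$;*

*(c) $\|(L-L^*)h\|_-\lesssim\|g\|_{H^4}\|h\|_{H^1}$;*

*(d) if $\omega,g\ge0$, then $(Lh,h)\le C\|g\|_{H^4}\|h\|\,\|h\|_+$.*

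*Proof.* Write $y=v+p$, and recall that $H^4(\mathbb R^3)\subset C_b^2$. We use three facts.

First, let $\Psi=\Psi(v,p,q)$ vanish at $q=0$. Its linear part in $q$ integrates to zero by symmetry, so
$$\Big|\int\Psi\,dm\Big|\le\int_0^1\!\!\int|q|^2\,|D_q^2\Psi(v,p,\tau q)|\,dm\,d\tau .\tag{2.1}$$
Second, $E(y)\lesssim E(v+z)$ and (H1) give
$$\int|q|^2E(y)\,dm\lesssim\langle v\rangle.\tag{2.2}$$
Third, uniformly in $\tau\in[0,1]$,
$$\Big\|\int|q|^2E(y)\,|H(v+\tau q)|\,dm\Big\|_-\lesssim\|H\| .\tag{2.3}$$
Indeed, by Cauchy–Schwarz and (2.2), the square of the left side is
$$\lesssim\iint\langle v\rangle^{-1}|q|^2E(y)H(v+\tau q)^2\,dm\,dv.$$
Translate $v$ by $\tau q$ and use (2.2) again.

(a) Apply (2.1) to $\Psi=\omega(y+q)[g(y)h(v+q)-g(y+q)h(v)]$, and then use (2.3).

(c) The substitutions $v\mapsto v-q$ and $q\mapsto-q$ show that
$$(L-L^*)h=\int a(y,q)\,h(v+q)\,dm,\qquad a(y,q)=\omega(y+q)g(y)-\omega(y)g(y+q).$$
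Write $h(v+q)=h(v)+\int_0^1q\cdot\nabla h(v+\tau q)\,d\tau$. For the first term use (2.1) and (2.2) with $\Psi=a$. For the second use $|a|\lesssim|q|E(y)\|g\|_{H^4}$ and (2.3).

(d) In the gain term use $h(v+q)h(v)\le\frac12h(v+q)^2+\frac12h(v)^2$. The same substitutions give
$$(Lh,h)\le\int h(v)^2\int\Big[\tfrac12\omega(y+q)g(y)+\tfrac12\omega(y)g(y+q)-(\omega g)(y+q)\Big]dm\,dv .$$
The bracket vanishes at $q=0$. By (2.1) and (2.2), the inner integral is $O(\langle v\rangle\|g\|_{H^4})$.

(b) Define $SH(v)=\int[H(v+p)-H(v+z)]\,dm$. Then
$$Lh=\int g(y)\big[\omega(y+q)h(v+q)-\omega(y)h(v)\big]dm+h\,S(\omega g).\tag{2.4}$$
Let $K_i$ be the unit cube centred at $i\in\mathbb Z^3$, and put $h_i=\|h\|_{C^2(B(i,3))}$. Then $\sum_ih_i^2\lesssim\|h\|_{H^4}^2$. It suffices to bound each term of (2.4) in $L^2(K_i)$ by $Ch_i\langle i\rangle\|g\|$.

By (2.1), on $K_i$ the first term is $\lesssim h_i\int|q|^2E(i+p)|g(v+p)|\,dm$. Minkowski's inequality and (2.2) give the required bound.

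For the second term write $S=\sum_{l\ge0}S_l$, where $S_l$ is the part with $l\le r<l+1$. By (H2), $S_0$ is bounded on $L^2$. Let $J(t)=\sin t/t$, so that $|tJ'(t)|\le2$. By rotation invariance, $S_l$ has the Fourier symbol
$$\int_{l\le r<l+1}\big[J(|\xi||p|)-J(|\xi|r)\big]dm .$$
The integrand is bounded by $2\log(r/|p|)\le|q|^2/|p|^2\le2|q|^2/r^2$. So (H1) gives $\|S_l\|_{L^2\to L^2}\lesssim l$ for $l\ge1$.

The convolution kernel of $S_l$ is supported at distances between $l-1$ and $l+1$ from the origin. Only boundedly many $l$ therefore connect two given cubes, and
$$\|S(\omega g)\|_{L^2(K_i)}\lesssim\sum_{i'}\langle i-i'\rangle\|\omega g\|_{L^2(K_{i'})}\lesssim\langle i\rangle\|g\|.\qquad\square$$

## 3. Uniform stability of the cutoff equation

Let $m$ satisfy (C), (H1) and (H2). Fix $\beta,T>0$ and $\delta\in[0,1]$. For $t\in[0,T]$ put
$$\kappa=\frac{\beta}{2T},\qquad\mu(t,v)=e^{-(\beta-\kappa t)\langle v\rangle^2}.$$
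Since $p\perp q$, we have $\mu(v+p)\mu(v+q)=\mu(v)\mu(v+z)$. Hence $F=\mu u$ solves $\partial_tF+\delta v\cdot\nabla_xF=Q_m(F)$ if and only if
$$\mathcal Pu:=\partial_tu+\delta v\cdot\nabla_xu+\kappa\langle v\rangle^2u=\Gamma_\mu(u,u).\tag{3.1}$$
Every $v$-derivative of $\mu$ is an admissible $\omega$, uniformly in $t$.

From now on, norms are in $(x,v)$. With $\partial$ running over the six coordinate derivatives, define
$$(u,w)_k=(u,w)+\sum_\partial(\partial^ku,\partial^kw),\qquad\|u\|_k^2=(u,u)_k,\qquad D_k^2=\|u\|_+^2+\sum_\partial\|\partial^ku\|_+^2 .$$
The norm $\|\cdot\|_k$ is equivalent to the $H^k(\mathbb R^6)$ norm. Applying this to $\langle v\rangle u$ shows that every derivative of $u$ of order at most $k$ has $\|\cdot\|_+$ norm $\lesssim D_k$. We also use the Sobolev inequality $\|u\|_{L^\infty_xH^l_v}\lesssim\|u\|_{l+2}$.

**Proposition 3.1.** *Let $0\le u_0\in\mathcal S$.*

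*(i) Equation (3.1) has a unique maximal solution that is continuous in $H^{12}$. It is nonnegative and continuous in every $H^k$. It exists on $[0,T]$ unless $\|u\|_{12}$ blows up.*

*(ii) For $k\ge13$,*
$$\frac d{dt}\|u\|_k^2\le C_k\big(1+\|u\|_{k-1}^2\big)\|u\|_k^2 .$$

*(iii) Let $\bar u\in C([0,T];\mathcal S)$ satisfy $\mathcal P\bar u=\Gamma_\mu(\bar u,\bar u)-R$. Suppose $\|u\|_6+\|\bar u\|_6\le M$ on $[0,t]$. Then for every $l\geq 0$,*
$$\|\langle x\rangle^l(u-\bar u)(t)\|\le C_{l,M}\Big(\|\langle x\rangle^l(u-\bar u)(0)\|+\sup_{[0,t]}\|\langle x\rangle^lR\|\Big).$$

*The constants depend on $\Lambda,\beta,T$, but not on $C_m$ or $\delta$.*

*Proof.* **Local solutions.** Consider the linear equation $\mathcal Pu=Z$. The commutator $[\partial^k,\mathcal P]u$ has $\|\cdot\|_-$ norm $\lesssim\|u\|_k$. Hence
$$\tfrac12\tfrac d{dt}\|u\|_k^2+\kappa D_k^2\le C\|u\|_kD_k+(Z,u)_k .\tag{3.2}$$
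Suppose the derivatives of $Z$ of order at most $k$ have $\|\cdot\|_-$ norms in $L^2_t$. Solving along characteristics and approximating, we get a unique solution in $C_tH^k$. It has $D_k\in L^2_t$ and satisfies (3.2).

The Leibniz rule reads
$$\partial\Gamma_\omega(g,h)=\Gamma_{\partial\omega}(g,h)+\Gamma_\omega(\partial g,h)+\Gamma_\omega(g,\partial h).$$
Let $k\ge12$. Apply Lemma 2.1, placing the factor with fewer derivatives in $L_x^\infty L^2_v$. This gives
$$\sum_{|\gamma|\le k}\|\partial^\gamma\Gamma_\mu(g,h)\|_-\lesssim C_m\big(\|g\|_k\|h\|_{k-1}+\|g\|_{k-1}\|h\|_k\big).\tag{3.3}$$
By (3.2) and (3.3), Picard iteration contracts in $C_tH^k$ on a time interval whose length is controlled by $C_m$ and the $H^k$ norm of the datum.

**Positivity.** Let $u_-=\max(-u,0)$. Testing (3.1) with $-u_-$ gives
$$\tfrac12\tfrac d{dt}\|u_-\|^2+\kappa\|u_-\|_+^2\le\big(\Gamma_\mu^+(u_-,|u|)+\Gamma_\mu^+(|u|,u_-)+\Gamma_\mu^-(|u|,u_-),\,u_-\big).$$
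By Lemma 2.1, the right side is $\lesssim C_m\|u\|_2\|u_-\|\,\|u_-\|_+$. Young's and Gronwall's inequalities give $u_-=0$.

**Proof of (ii).** By (3.2) and Young's inequality, it suffices to show
$$(\Gamma_\mu(u,u),u)_k\le C\|u\|_{k-1}\|u\|_kD_k .\tag{3.4}$$
For the part $|q|>1$ of $m$, this follows from (3.3) with $2\Lambda$ in place of $C_m$. So assume $m$ is supported in $|q|\le1$.

Lemma 2.2(d) handles the undifferentiated term. The other terms are positive multiples of
$$\big(\Gamma_{\partial^l\mu}(\partial^iu,\partial^ju),\,\partial^ku\big),\qquad l+i+j=k .$$

- If $j=k$, use (d) and $u\ge0$.
- If $j\le k-2$ and $i\le k-7$, then (a) gives the bound $C\|u\|_{i+6}\|u\|_kD_k$.
- If $i\ge k-6$, then $j\le6$, and (b) gives the bound $C\|u\|_k\|u\|_{12}D_k$.

The remaining case is $j=k-1$. Here the operator is $L=\Gamma_\mu(\partial u,\cdot)$ or $L=\Gamma_{\partial\mu}(u,\cdot)$. Put $L'=[\partial,L]$ and $L''=[\partial,L']$. These are sums of operators $\Gamma_\omega(g,\cdot)$ in which $g$ is a derivative of $u$ of order at most 3.

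Let $w=\partial^{k-1}u$ and $w_1=\partial^{k-2}u$. Integration by parts gives $(Lw,\partial w)=-(L'w,w)-(L^*w,\partial w)$. We also have $L'w=\partial(L'w_1)-L''w_1$. Therefore
$$2(Lw,\partial w)=((L-L^*)w,\partial w)+(L'w_1,\partial w)+(L''w_1,w).$$
By (c) and (a), this is $\lesssim\|u\|_9\|u\|_kD_k$. This proves (3.4) and (ii).

By (ii) and induction on $k$, no $H^k$ norm blows up while $\|u\|_{12}$ is bounded. This completes the proof of (i).

**Proof of (iii).** The difference $h=u-\bar u$ solves
$$\mathcal Ph=\Gamma_\mu(u,h)+\Gamma_\mu(h,\bar u)+R .$$
Let $\psi=\min(\langle x\rangle,K)^l$, so that $|\nabla\psi|\le l\psi$. Since $\psi$ depends only on $x$, it can be moved into either argument of $\Gamma_\mu$.

Test the equation with $\psi^2h$. Use Lemma 2.2(d) and (b) for the small jumps, and Lemma 2.1 for the large ones. We obtain
$$\tfrac12\tfrac d{dt}\|\psi h\|^2+\kappa\|\psi h\|_+^2\le C(l+M)\|\psi h\|\,\|\psi h\|_++\|\psi R\|\,\|\psi h\| .$$
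Apply Young's and Gronwall's inequalities, and let $K\to\infty$. $\square$

**Corollary 3.2.** *As long as $\|u\|_{12}\le M$, the function $F=\mu u$ stays in a bounded subset of $\mathcal G_{\beta/4}$ that depends only on $M,u_0,\Lambda,\beta,T$.*

*Proof.* Part (ii) bounds every $H^k$ norm of $u$. Part (iii) with $\bar u=0$ bounds every $\|\langle x\rangle^lu\|$. Interpolate, and note that $e^{\beta|v|^2/4}\mu$ is bounded in $\mathcal S(\mathbb R^3)$. $\square$

Bounded subsets of $\mathcal G_\beta$ are relatively compact. On such a set, convergence in $L^2$ therefore implies convergence in $\mathcal G_\beta$. In particular, $F$ is continuous in time with values in $\mathcal G_{\beta/4}$.

## 4. The scattering kernels

Write $\theta=\theta_{\alpha\Phi}(b,r)$, $\lambda=4\alpha/r^2$ and $\zeta=\lambda b^{-s}$. For $b\ge1$ we have $\theta=0$. The change of variables in the next proof comes from [DR] and [LW, Lemma 3.1].

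**Lemma 4.1.** *For $0<b<1$,*
$$0\le\theta\lesssim\min(1,\zeta),\qquad|\theta-\lambda I(b)|\lesssim\zeta^2,\qquad0\le I(b)\lesssim b^{-s}.$$
*If $s=1$, then $I(b)=1/b+O(1)$. If $s>0$, then for all $b,r>0$,*
$$\theta_{\alpha\Phi}(\alpha^{1/s}b,r)\to\theta_{|x|^{-s}}(b,r)\qquad\text{as }\alpha\to0 .$$

*Proof.* On the set $\{\lambda\phi<1\}$, the function $X(\rho)=\rho\sqrt{1-\lambda\phi(\rho)}$ increases strictly from $0$ to $\infty$. The classical formula for the deflection angle is
$$\theta=\pi-2\int_{X>b}\frac{b\,d\rho}{\rho\sqrt{X^2-b^2}} .$$
We have $\rho X'/X=1+D$, where $D=\lambda k/(2(1-\lambda\phi))\ge0$. The substitution $\tau=b/X$ gives
$$\theta=2\int_0^1\frac{D}{1+D}\Big|_{\rho=X^{-1}(b/\tau)}\frac{d\tau}{\sqrt{1-\tau^2}}.\tag{4.1}$$

By (P1), $|k|+\rho|k'|\lesssim\rho^{-s}$ on $(0,1)$, and $k=0$ on $(1,\infty)$. This gives the bound on $I$. The bounds on $\theta$ are then trivial for $\zeta>\frac12$.

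Let $\zeta\le\frac12$. Then $\lambda\phi(\rho)\le\zeta$ and $b/\tau\le\rho\le(1+\zeta)b/\tau$. Since $X(1)=1$, the numbers $\rho$ and $b/\tau$ lie on the same side of 1. Hence
$$\frac D{1+D}=\frac\lambda2\,k(b/\tau)+O(\zeta^2),$$
which proves the bounds on $\theta$.

For $s=1$ we have $k(\rho)=1/\rho+O(1)$ on $(0,\infty)$, so $I=1/b+O(1)$.

Finally, $\theta_{\alpha\Phi}(\alpha^{1/s}b,r)$ is the deflection angle at $(b,r)$ for the potential $\chi(\alpha^{1/s}\rho)\rho^{-s}$. This potential tends to $\rho^{-s}$ in $C^1_{\rm loc}(0,\infty)$. Apply dominated convergence in (4.1). $\square$

In a collision $(v,v_*)\to(v',v_*')$, put $z=v_*-v$, $q=v'-v$ and $p=v_*'-v$. Then $p+q=z$, $p\perp q$ and $|q|=r\sin(\theta/2)$. When $\theta>\pi/2$ we exchange $p$ and $q$, which does not change $F(v+p)F(v+q)$.

Let $m_\alpha$ be the resulting image of the measure $d_\alpha^{-1}r\,dz\,\mathbf 1_{b<1}\,b\,db\,d\varphi$, where $\varphi$ is the azimuth. It is a collision measure satisfying (C), and $Q_\alpha=Q_{m_\alpha}$.

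**Lemma 4.2.** *The measures $m_\alpha$ satisfy (H1) and (H2) with $\Lambda$ independent of $\alpha$.*

*Proof.* Direct integration gives
$$\mathcal J(a):=\int_0^1\min(1,a^2b^{-2s})\,b\,db\lesssim\begin{cases}a^2,&s<1,\\ a^2\log(e+1/a),&s=1,\\ a^{2/s},&s>1.\end{cases}$$
We have $|q|\lesssim r\zeta\lesssim(\alpha/r)b^{-s}$. So the density in (H1) is at most a constant times $d_\alpha^{-1}r\mathcal J(\alpha/r)$. In the three cases this is bounded, up to a constant, by
$$r^{-1},\qquad r^{-1}\log(e+r),\qquad r^{1-2/s}.\tag{4.2}$$
This proves (H1).

Let $c=\max(\cos\frac\theta2,\sin\frac\theta2)$. The integral in (H2) equals
$$8\pi^2d_\alpha^{-1}\int_0^1Y(b)\,b\,db,\qquad Y(b)=\int_0^1\big[J(|\xi|rc)-J(|\xi|r)\big]r^3dr .$$
Put $a=\alpha b^{-s}$. Since $|Y|\le1$ and $\mathcal J(\alpha)\lesssim d_\alpha$, it suffices to prove $|Y|\lesssim a^2$. Taking absolute values inside $Y$ would lose a logarithm, so we use a cancellation.

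Let $r_0=(Ka)^{1/2}$, with $K$ a large constant. The range $r<r_0$ contributes $O(a^2)$, so we may assume $r_0<1$. For $r\ge r_0$, the number $\zeta=4a/r^2$ is small, and Lemma 4.1 gives
$$c^4=1-\frac{\theta^2}2+O(\theta^4)=1-\frac{y_0}{r^4}+O(a^3r^{-6}),\qquad y_0=8\alpha^2I(b)^2\lesssim a^2.$$
For large $K$ we have $y_0\le r_0^4/2$. Since $|tJ'|\le2$, replacing $c$ by $(1-y_0/r^4)^{1/4}$ changes $Y$ by at most $C\int_{r_0}^\infty a^3r^{-3}dr\lesssim a^2$.

In the variable $y=r^4$, what remains is
$$\frac14\int_{r_0^4}^1\Big[J\big(|\xi|(y-y_0)^{1/4}\big)-J\big(|\xi|y^{1/4}\big)\Big]dy .$$
The two terms are translates of each other by $y_0$, and $|J|\le1$. So this expression is at most $y_0/2\lesssim a^2$ in absolute value. $\square$

Write $[H]_\beta=\|\langle x\rangle^2e^{\beta|v|^2}H\|$. This norm dominates the $L^1$ norm.

**Lemma 4.3.** *For $f$ in a bounded subset of $\mathcal G_\beta$,*
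$$[Q_0(f)]_\beta\lesssim1,\qquad[Q_\alpha(f)-Q_0(f)]_\beta\lesssim\eta_\alpha .$$
*On such a set, the maps $Q_0$ and $\eta_\alpha^{-1}(Q_\alpha-Q_0)$ are continuous for the norm $[\,\cdot\,]_\beta$, uniformly in $\alpha$.*

*Proof.* The derivatives of $G$ of orders 1 to 4 along great circles are bounded by a constant times
$$\Xi=r^2\langle r\rangle^{-10}\langle x\rangle^{-10}\langle v\rangle^{-10}e^{-\beta|v|^2}.$$
Indeed, the energy $|v|^2+|v_*|^2\ge\max(|v|^2,r^2/2)$ is constant on the collision sphere. The factor $r^2$ for small $r$ arises because the function $w\mapsto f(V+w)f(V-w)$ is even, so its gradient vanishes at $w=0$.

Expand $G$ along the geodesics from $\sigma_0$ and average over their directions. The odd terms cancel, and we obtain
$$A(\theta)=\tfrac14\theta^2\Delta_{S^2}G(\sigma_0)+O(\theta^4\,\Xi),\qquad|A(\theta)-A(\theta')|\lesssim|\theta^2-\theta'^2|\,\Xi .\tag{4.3}$$

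In $Q_L$ we may replace the outer divergence by $(\nabla_v-\nabla_{v_*})\cdot$ under the integral, as in [GS]. At fixed $v+v_*$, the operator $\nabla_v-\nabla_{v_*}$ is twice the gradient in $v-v_*$. Hence
$$Q_L(f)=8\pi\int r^{-3}\Delta_{S^2}G(\sigma_0)\,dv_* .$$
In each case we now find $e_\alpha$ such that $|Q_\alpha(f)-Q_0(f)|\lesssim\int e_\alpha(r)\,\Xi\,dv_*$. It then suffices to check that
$$\int_0^\infty e_\alpha(r)\,r^4\langle r\rangle^{-10}dr\lesssim\eta_\alpha .\tag{4.4}$$
For $s\le1$, by (4.3) we can take
$$e_\alpha=\Big|\frac{\pi r}{2d_\alpha}\int_0^1\theta^2b\,db-\frac{8\pi}{r^3}\Big|+\frac r{d_\alpha}\int_0^1\theta^4b\,db .$$

*Case $s<1$.* Lemma 4.1 gives
$$|\theta^2-\lambda^2I^2|+\theta^4\lesssim\min(\zeta^2,\zeta^3)\le\zeta^{2+\vartheta}.$$
This is integrable against $b\,db$, because $s(2+\vartheta)<2$. Since $\lambda^2=16\alpha^2r^{-4}$, we get $e_\alpha\lesssim\alpha^\vartheta r^{-3-2\vartheta}$. This gives (4.4).

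*Case $s=1$.* For $\lambda<b<1$ we have $\theta^2=\lambda^2b^{-2}+O(\lambda^2b^{-1}+\lambda^3b^{-3})$. For $b\le\lambda$ we use $\theta\le\pi$. Thus, for every $\lambda>0$,
$$\int_0^1\theta^2b\,db=\lambda^2\log_+(1/\lambda)+O(\lambda^2),\qquad\int_0^1\theta^4b\,db\lesssim\lambda^2 .$$
Also $|\log_+(1/\lambda)-\log(1/\alpha)|\le|\log(r^2/4)|$. Hence
$$e_\alpha\lesssim\frac{r^{-3}(1+|\log r|)}{\log(1/\alpha)},$$
which gives (4.4).

*Case $s>1$.* Rescale $b$ by $\alpha^{1/s}$. By (4.3) we can take
$$e_\alpha=r\int_0^\infty\big|\theta_{\alpha\Phi}(\alpha^{1/s}b,r)^2-\theta_{|x|^{-s}}(b,r)^2\big|\,b\,db .$$
By Lemma 4.1, the difference of squares tends to zero pointwise, and each square is $\lesssim\min(1,r^{-4}b^{-2s})$. Moreover,
$$r\int_0^\infty\min(1,r^{-4}b^{-2s})\,b\,db\lesssim r^{1-4/s}.$$
By dominated convergence, the left side of (4.4) tends to zero. We define $\eta_\alpha$ as $\alpha$ plus this quantity.

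The same formulas bound $Q_0(f)$. All the estimates are linear in $G$. Applying them to the difference of the functions $G$ built from $f$ and $\tilde f$ gives the same bounds, multiplied by a $\mathcal G_\beta$ seminorm of $f-\tilde f$. This proves the continuity statement. $\square$

## 5. Proof of Theorem 3

**(b)** Use Section 3 with $m=m_\alpha$. By Lemma 4.2, its constants do not depend on $\alpha$. The function $\bar u=f/\mu$ satisfies $\mathcal P\bar u=\Gamma_\mu(\bar u,\bar u)-R$, where
$$R=\mu^{-1}\big[Q_\alpha(f)-Q_0(f)-(\delta-\delta_0)\,v\cdot\nabla_xf\big].$$
Put $\eta=\eta_\alpha+|\delta-\delta_0|$. Lemma 4.3 gives $\|\langle x\rangle^2R\|\le C\eta$.

Let $u$ solve (3.1) with datum $\bar u(0)$, and let $M=\sup_{[0,T]}\|\bar u\|_{12}$. Let $[0,t_\alpha]\subset[0,T]$ be the largest interval on which $u$ exists and $\|u\|_{12}\le M+1$. On this interval, Proposition 3.1(ii) and (iii) give
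$$\|u\|_{13}\le C,\qquad\|\langle x\rangle^2(u-\bar u)\|\le C\eta .$$
By interpolation, $\|u-\bar u\|_{12}\le C\eta^{1/13}$. This is at most $\frac12$ when $\eta$ is small. Continuity and Proposition 3.1(i) then force $t_\alpha=T$.

Set $F^\alpha=\mu u$. Corollary 3.2 gives the uniform bound, and Cauchy–Schwarz gives the $L^1$ estimate.

**(a)** Take $\delta=\delta_0$, and take $T=1$ in the definition of $\mu$. By Proposition 3.1(ii), $y=\|u\|_{13}^2$ satisfies $y'\le C(1+y)y$. So the solutions $F^\alpha$ exist on a common interval $[0,T_0]$, and they are bounded in $\mathcal G_{\beta/4}$ there.

By Lemma 4.3, $\partial_tF^\alpha$ is bounded in $L^2$. By Arzelà–Ascoli, a subsequence converges in $C([0,T_0];\mathcal G_{\beta/4})$. By Lemma 4.3 again, the limit solves (1.2).

For uniqueness, note that regular solutions of (1.1) are unique, by Proposition 3.1(i) with a small enough $\beta$. By (b), two regular solutions of (1.2) with the same datum are therefore limits of the same family. $\square$

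## 6. The particle system

We use the following result, stated for dimension three.

**Theorem A** (Deng–Jiang–Wu [DJW, main theorem]). *Let $U$ be radial, nonnegative, nonincreasing and supported in the unit ball. Assume that:*

- *$U$ is $C^2$ on $0<|x|<1$, is unbounded near $0$, and tends to $0$ with bounded derivatives at $|x|=1$;*
- *$U'\neq0$ and $\rho U''+2U'\ge0$ on $(0,1)$;*
- *$|U'(1-h)|\gtrsim h^\nu$ for small $h>0$, for some $\nu\ge3$.*

*Let $F$ solve $\partial_tF+v\cdot\nabla_xF=B_U(F)$ on $[0,t_1]$, with a probability density $F_0$ as datum. Suppose that*
$$\|e^{2\beta|v|^2}F\|_{L^\infty}\le M,\qquad\sum_{i\in\mathbb Z^3}\ \sup_{|x-i|\le\sqrt3,\ v}e^{2\beta|v|^2}\big(|F_0|+|\nabla_xF_0|\big)\le M .$$
*Consider the particle system of Section 1.1 with pair potential $U(\cdot/\varepsilon)$, initial density $F_0$ and $N=\varepsilon^{-2}$. If $\varepsilon\le\varepsilon_0(U,t_1,\beta,M)$, then*
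$$\|f_j(t)-F(t)^{\otimes j}\|_{L^1}\le\varepsilon^\gamma\qquad\text{for }t\le t_1,\ j\le|\log\varepsilon|,$$
*where $\gamma>0$ depends only on $\nu$.*

Under (P1) and (P2), the potential $U=\alpha\Phi$ satisfies these hypotheses for each $\alpha$.

### Proof of the convergence in Theorem 1

We treat $\delta=1$ and $\delta=\alpha$ together, since the latter is needed for Theorem 2. Let $N\varepsilon^2d_\alpha=1/\delta$. Let $F$ be a regular solution of (1.1) on $[0,T]$ with datum $f_0$. Put $\ell=(\delta d_\alpha)^{-1/2}$ and
$$\tilde F(t,x,v)=\ell^3F(\ell t/\delta,\ell x,v).$$
Then $\tilde F$ has mass one and solves $\partial_t\tilde F+v\cdot\nabla_x\tilde F=B_{\alpha\Phi}(\tilde F)$.

The rescaled trajectories $\tilde x_i(t)=x_i(\ell t)/\ell$ obey Newton's equations with interaction range $\tilde\varepsilon=\varepsilon/\ell$. Their initial density is $\tilde F(0)$, and $N=\tilde\varepsilon^{-2}$. This is the setting of Theorem A. The rescaling preserves $L^1$ distances.

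Fix an integer $K\ge1$ and a rational $T>0$, and suppose that
$$|F|+|\nabla_xF|\le K\langle x\rangle^{-4}e^{-2|v|^2/K}\quad\text{on }[0,T].\tag{6.1}$$
Then Theorem A applies to $\tilde F$, with parameters that depend only on $K,T,\alpha,\delta$. So there is $\varepsilon_{K,T}(\alpha)>0$, valid for both choices of $\delta$, such that $\varepsilon\le\varepsilon_{K,T}(\alpha)$ implies
$$\sup_{t\le T}\|f_j(\delta t)-F(t)^{\otimes j}\|_{L^1}\le\alpha\qquad\text{for }j\le1/\alpha.\tag{6.2}$$
Enumerate the countably many pairs $(K,T)$. Define $\varepsilon_*(\alpha)$ as the minimum of $\varepsilon_{K,T}(\alpha)$ over the first $\lfloor1/\alpha\rfloor$ pairs. It depends only on $\Phi$.

Now take $f$ as in Theorem 1. We may assume that $T<T_*$ is rational. By Theorem 3(b) with $\delta=\delta_0=1$, the solutions $F^\alpha$ satisfy (6.1) with a single $K$ for all small $\alpha$. Hence (6.2) holds for all small $\alpha$ and all $\varepsilon\le\varepsilon_*(\alpha)$.

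Both $F^\alpha$ and $f$ are probability densities, so
$$\|(F^\alpha)^{\otimes j}-f^{\otimes j}\|_{L^1}\le j\|F^\alpha-f\|_{L^1}\le Cj\eta_\alpha .$$
Since $\alpha\lesssim\eta_\alpha$, the estimate in Theorem 1 follows. $\square$

### Proof of Theorem 2

We use the standard nondivergence form
$$Q_L(f)=\bar a:D_v^2f+16\pi^2f^2,\qquad\bar a=2\pi\big(|z|^{-1}P_z^\perp\big)*f .\tag{6.3}$$

**Lemma 6.1.** *Let $0\le f\in C([0,T];\mathcal S)$ solve the Landau equation, homogeneous or not, with $f(0)\le Me^{-\beta|v|^2}$. Then $e^{\beta'|v|^2}f\in C([0,T];\mathcal S)$ for some $\beta'>0$.*

*Proof.* Choose $C$ such that $0\le\bar a\le C\,\mathrm{Id}$ and $16\pi^2f\le C$. The function
$$M\exp\Big(Ct-\frac{\beta|v|^2}{1+4C\beta t}\Big)$$
is a supersolution of the linear equation with coefficients $\bar a$ and $16\pi^2f$. By the maximum principle it bounds $f$. Gaussian bounds for all derivatives follow from the inequality $\|f\|_{C^l}^2\lesssim\|f\|_{C^0}\|f\|_{C^{2l}}$ on unit balls. Continuity in time follows by compactness, as after Corollary 3.2. $\square$

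Guillen and Silvestre [GS, Theorem 1.2 and Section 2] prove the following for data such as $g_0$. The homogeneous equation has a unique global nonnegative smooth solution $g$, and it is bounded in $\mathcal S(\mathbb R^3)$ on bounded time intervals.

By Lemma 6.1 and (6.3), all derivatives of $g$ in $(t,v)$ have Gaussian decay, with a common exponent on each bounded time interval. Since $Q_L$ is quadratic,
$$f(t,x,v)=n(x)\,g(n(x)t,v)$$
is a regular solution of (1.2) with $\delta_0=0$ on every $[0,T]$. Apply Theorem 3(b) with $\delta=\alpha$, and then (6.2). The total error is at most $Cj(\eta_\alpha+\alpha)\lesssim j/\log(1/\alpha)$. $\square$

## 7. The rate is optimal for $s=1$

Take $f_0=n(x)g_0(v)$, where $n$ and $g_0$ are smooth compactly supported probability densities and $\{g_0>0\}$ is the open unit ball. Let $\delta=\delta_0=1$ and $0<T<T_*$. Put
$$\Delta_\alpha=\sup_{t\le T}\|F^\alpha(t)-f(t)\|_{L^1}.$$
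By (6.2), it suffices to show that $\Delta_\alpha\ge c/\log(1/\alpha)$ for small $\alpha$.

Choose $0\le\psi\in C_c^\infty(\{|v|>1\})$, positive on the sphere $|v|=6/5$. The weak form of the collision operator is
$$\int Q_\alpha(F)\psi\,dv=\iint F(v)F(v_*)\,K_\alpha\,dv\,dv_*,\qquad K_\alpha=\frac{\pi r}{d_\alpha}\int_0^1A^\psi\,b\,db .$$
Here $A^\psi$ is the azimuthal mean of $\psi(v')+\psi(v_*')-\psi(v)-\psi(v_*)$.

Taylor's formula gives $|A^\psi|\lesssim\min(1,r^2\theta^2)$. By (4.2), $|K_\alpha|\lesssim r^{-1}\log(e+r)$. Since $F^\alpha$ and $f$ have a common Gaussian bound,
$$\Big|\iint\big(Q_\alpha(F^\alpha)-Q_\alpha(f)\big)\psi\,dx\,dv\Big|\lesssim\Delta_\alpha .$$
Subtract (1.2) from (1.1) and test with $\psi$. For $t\le T$ this yields
$$\Big|\int_0^tH_\alpha(\tau)\,d\tau\Big|\lesssim\Delta_\alpha\log\frac1\alpha,\qquad H_\alpha=\log\frac1\alpha\iint\big(Q_\alpha(f)-Q_L(f)\big)\psi\,dx\,dv .\tag{7.1}$$

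At time zero, $Q_L(f_0)$ vanishes on the support of $\psi$, by (6.3). So does the loss term of $Q_\alpha(f_0)$. Only the nonnegative gain term remains in $H_\alpha(0)$.

Rescale $b$ by $\alpha$, and use Lemma 4.1 and Fatou's lemma. It follows that $\liminf H_\alpha(0)$ is at least the corresponding gain integral for the unscreened Coulomb potential. That integral is positive. Indeed, Rutherford scattering attains every angle in $(0,\pi)$, and the velocities $0.9e_1$ and $0.9e_2$ can produce the speed $6/5$.

By Lemma 4.3, the functions $H_\alpha$ are equicontinuous. So $H_\alpha\ge c>0$ on a fixed interval $[0,t]$ for all small $\alpha$. Now (7.1) gives the claim, and the proof of Theorem 1 is complete. $\square$
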